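\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\La}{\Lambda}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Exceptional Times in Three Dimensions]{Exceptional Times for Critical Dynamical Percolation in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider dynamical bond percolation on $\Z^3$ at the critical parameter. We show that almost surely there are times at which the origin lies in an infinite cluster, and that these times form a set of positive Hausdorff dimension. The proof builds on the static one-arm and two-point estimates of Guo, Li and Zeng.
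\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and Main Result}

In \emph{dynamical percolation} on $\Z^d$, every edge is open with probability $p$ and is resampled at rate one, independently of the other edges. This defines a stationary process $(\omega_t)_{t\ge0}$ of percolation configurations. We take $p=p_c$, and call $t$ \emph{exceptional} if the cluster of the origin in $\omega_t$ is infinite.

H\"aggstr\"om, Peres and Steif \cite{HPS97} introduced the model and raised the question of whether exceptional times exist. They showed that there are none in high dimensions, which by \cite{FH17} means $d\ge11$. In the plane they do exist. This was proved by Schramm and Steif \cite{SS10} for site percolation on the triangular lattice and by Garban, Pete and Schramm \cite{GPS10} for $\Z^2$; see also \cite{TV23} and the survey \cite{Ste09}. The dimensions $3\le d\le10$ have remained open.

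In these dimensions, even the absence of an infinite cluster at a fixed time is recent, see \cite{KN24,BR26}. Feng \cite{Fen26} then showed that the one-arm probability decays polynomially, and Guo, Li and Zeng \cite{GLZ26} showed that on $\Z^3$ it is quasi-multiplicative. We use their results to answer the dynamical question for $d=3$.

From now on $d=3$. Let $\La_n=[-n,n]^3\cap\Z^3$ and $\pi(n)=\P(0\lr\partial\La_n)$. Put $u=(1,0,0)$. Let $\Pi(n)$ be the event that, in $\La_n$ with the edge $\{0,u\}$ deleted, the clusters of $0$ and $u$ are distinct and both meet $\partial\La_n$. Set
\[
\alpha(n)=\P(\Pi(n)),\qquad M(n)=n^3\alpha(n),\qquad
\beta_*=\limsup_{n\to\infty}\frac{\log(1/\pi(n))}{\log M(n)}.
\]
One should think of $M(n)$ as the number of pivotal edges at scale $n$.

\begin{theorem}\label{T:main}
For critical dynamical bond percolation on $\Z^3$, the set of exceptional times is almost surely non-empty and has Hausdorff dimension at least $1-\beta_*>0$. Moreover, for every $\gamma>\beta_*$ there is $C<\infty$ such that for all $R\ge1$ and $0<t\le1$,
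\begin{equation}\label{eq:main}
\P\big(0\lr\partial\La_R\text{ in both }\omega_0\text{ and }\omega_t\big)\le Ct^{-\gamma}\pi(R)^2 .
\end{equation}
\end{theorem}

\begin{remark}
On the triangular lattice the analogue of $1-\beta_*$ is $31/36$, which is the exact dimension \cite{GPS10}.
\end{remark}

\begin{remark}
Apart from classical inequalities, we use two external results, stated as Theorems \ref{T:GLZ} and \ref{T:Feng}. Both come from recent preprints and are not reproved here. The proof of the first in \cite{GLZ26} quotes an annulus estimate from a companion paper, which is listed there as in preparation.
\end{remark}

\subsection{Proof Strategy}

Exceptional times follow from \eqref{eq:main} by the second moment method, as in \cite{SS10}. We prove \eqref{eq:main} in three steps.

The first is a separation estimate for two distinct clusters, uniform over all boundary conditions. Its iteration over scales follows Kesten \cite{Kes87} and Lawler \cite{Law96}. The planar topology of \cite{Kes87} is replaced by a simple observation: given one cluster, the other is unlikely to come close to any chosen point of it. We prove the estimate in $L^2$ for mixtures of boundary conditions, because noise outside a box produces such a mixture. It plays the role of the coupled quasi-multiplicativity in \cite{GPS10}.

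The second step shows that $M(n)$ exceeds $1/\pi(n)$ by a power, so that $\beta_*<1$. The planar counterparts are the inequality of Kesten and Zhang \cite{KZ87} and that of Beffara in the appendix of \cite{GPS10}. We use the last pivotal edge decomposition of Aizenman and Barsky \cite{AB87}, and gain a constant factor at each scale.

The third step shows that, by time $1/M(r)$, the dynamics decorrelates connection events nearly as well as resampling whole blocks of side $r$. For one block this is a first and second moment computation for the Fourier spectrum, as in \cite{GPS10}. We combine the blocks by interpolating between two commuting generators. The revealment inequality of \cite{SS10} is then applied to the blocks, where it loses only a logarithmic factor.

\subsection{Outline}
Section \ref{S:prelim} states the static inputs and derives a gluing lemma. Sections \ref{S:sep} and \ref{S:piv} contain the first two steps. Section \ref{S:pf} contains the third step and proves Theorem \ref{T:main}. Section \ref{S:lim} lists what remains open.

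\section{Preliminaries}\label{S:prelim}

\subsection{Notation and one-arm estimates}

We write $|x|$ for the sup norm, $\La_r(x)=x+\La_r$ and $\partial\La_r=\{|x|=r\}$, omitting integer parts. For a box $b=\La_r(x)$, put $\lambda b=\La_{\lambda r}(x)$. An edge is \emph{inside} a set if both its endpoints are in the set. A path \emph{off} a set uses none of its vertices. The constants $c,C$, and those implicit in $\lesssim,\gtrsim,\asymp$, are absolute unless indicated. We use the Harris and BK inequalities freely, see \cite{Gri99}.

Let $\pi(r,R)=\P(\La_r\lr\partial\La_R)$, with the value $1$ if $R\le r$. Let $\alpha(r,R)$ be the probability that the annulus $\{r\le|x|\le R\}$ contains two distinct clusters joining its two boundaries.

A \emph{network} is a finite graph whose edges are open independently, with arbitrary probabilities in $[0,1]$. Conditioning on the states of some edges turns a network into another network.

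\begin{theorem}[Theorem 1.1 in \cite{GLZ26}]\label{T:GLZ}
There are $0<\kappa\le a<1$ and $K_0<\infty$ such that, for $1\le r\le R$ and $x\ne0$,
\begin{gather}
(r/R)^a\lesssim \pi(R)/\pi(r)\asymp\pi(r,R)\lesssim(r/R)^\kappa,\label{eq:arm}\\
\P(0\lr x\text{ in }\La_{K_0|x|})\asymp\pi(|x|)^2.\label{eq:tau}
\end{gather}
\end{theorem}

\begin{theorem}[Theorem 2 in \cite{Fen26}, in the form (2.9) of \cite{GLZ26}]\label{T:Feng}
In a network, let $U,U'$ be sets of vertices and let $o\notin U$. Suppose that $\P(U'\lr\Gamma)\ge q$ for every deterministic simple path $\Gamma$ from $o$ to $U$. Then $\P(o\lr U')\ge\frac q3\,\P(o\lr U)$.
\end{theorem}

The vertex $o$ may be replaced by a set disjoint from $U$, by joining that set to a new vertex with edges that are always open.

We note two consequences of \eqref{eq:arm}. Since $a<1$,
\begin{equation}\label{eq:sum}
\sum_{j=0}^R\pi(r,j)\lesssim R\,\pi(r,R)\qquad(0\le r\le R,\ R\ge1).
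\end{equation}
Next, for each $\eps>0$, with probability at least $c(\eps)$ no open path of diameter $\eps r$ or more meets $\La_r$. To see this, cover $\La_r$ by $C(\eps)$ boxes so small that each is met by such a path with probability at most $1/2$, and use Harris's inequality. For bounded $r$, close all the edges instead. We call this fact \emph{blocking}.

\subsection{Gluing along chains of boxes}

Fix $K=100+6K_0$. A network is \emph{clean} on a box if it contains that box, with all its lattice edges at parameter $p_c$, and its other edges meet the box only at the boundary. A \emph{chain} is a sequence of boxes $b_i=\La_{\rho_i}(x_i)$, $0\le i\le n$, with $\rho_i\ge1$, $|x_{i+1}-x_i|\le\rho_i$ and $\frac12\le\rho_{i+1}/\rho_i\le2$. Its \emph{tube} is $\bigcup_iKb_i$.

The next lemma is a version of the quasi-multiplicativity condition of Basu and Sapozhnikov \cite{BS17}. That their condition follows from the two theorems above is pointed out in \cite{GLZ26}.

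\begin{lemma}\label{L:chain}
Let $b_0,\dots,b_n$ be a chain in a network that is clean on every $Kb_i$. If $S,S'$ are disjoint from the tube, then
\[
\P(S\lr b_n)\ge c^n\,\P(S\lr b_0),\qquad
\P(S\lr S')\ge c^{n+1}\,\P(S\lr b_0)\,\P(S'\lr b_n).
\]
\end{lemma}

\begin{proof}
Let $b$ have radius $\rho$. We first show that for connected sets $\Gamma,\Gamma'\subset3b$ of diameter at least $\rho/2$,
\begin{equation}\label{eq:pp}
\P(\Gamma\lr\Gamma'\text{ in }Kb)\ge c.
\end{equation}
We may assume that $\rho$ is large. Put $k=\rho/100$. Choose $w_0\in\Gamma$ and $w_0'\in\Gamma'$ at distance at least $\rho/4$. For $i\le k$ choose $w_i\in\Gamma$ and $w'_i\in\Gamma'$ with $|w_i-w_0|=|w_i'-w_0'|=i$. Let $N$ count the pairs $(i,j)$ with $w_i\lr w_j'$ in $Kb$. By \eqref{eq:tau}, $\E N\gtrsim k^2\pi(k)^2$.

Let $\ell=|w_i-w_{i'}|\ge|i-i'|$. The probability that both $w_i$ and $w_{i'}$ are joined to $\partial\La_{10k}(w_0)$ is at most
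\[
\pi(\ell/3)^2\pi(2\ell,8k)\lesssim\pi(|i-i'|)\pi(k).
\]
The same holds, independently, around $w_0'$. By \eqref{eq:sum}, $\E N^2\lesssim k^4\pi(k)^4$, and \eqref{eq:pp} follows.

Every path from $S$ to $b_i$ contains a lattice path in $3b_i$ of diameter at least $\rho_i$. So Theorem \ref{T:Feng} and \eqref{eq:pp} give
\[
\P(S\lr\Gamma')\ge c\,\P(S\lr b_i)
\]
for every connected $\Gamma'\subset3b_i$ of diameter at least $\rho_i/2$. Taking $\Gamma'=b_{i+1}$ proves the first claim. It also follows that every path from $S'$ to $b_n$ is joined to $S$ with probability at least $c\,\P(S\lr b_n)$. A second use of Theorem \ref{T:Feng} proves the second claim.
\end{proof}

We will often start a chain from a sphere of radius of order $r$. This means that we cover the sphere by boundedly many boxes of radius a small multiple of $r$, and start from the box that is most likely to be reached.

\section{Separation of Two Clusters}\label{S:sep}

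We state the separation estimate in Section \ref{S:statement} and prove it in Section \ref{S:sepproof}. In Section \ref{S:join} we use it to join pairs of clusters across an annulus. Throughout, $r\ge r_0$, where $r_0$ is a large constant.

\subsection{Boundary Conditions and Pockets}\label{S:statement}

Define the \emph{depth} of $x$ either by $h(x)=|x|-r$ (the outward case) or by $h(x)=r-|x|$ (the inward case). Let $H_s=\{0\le h\le s\}$, and call $H_{r/4}$ the \emph{layer}. A \emph{boundary condition} $\xi$ is a partition of $\partial\La_r$ with two distinct marked classes $A,B$. We consider percolation in the layer with each class wired. For $s\le r/4$ let
\[
T_s^\xi=\ind\{A\nlr B\text{ in the whole layer, and both $A$ and $B$ are joined to depth }s\}.
\]
We write $T^\xi=T^\xi_{r/4}$.

Let $b,b'$ be boxes centred at depth $s$. Suppose that the \emph{pockets} $P=Kb$ and $P'=Kb'$ lie in $\{s/2<h<r/4\}$, at distance more than one from each other. Let $S^\xi(b,b')$ be the indicator of the event that
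\begin{itemize}
\item $A\lr b$ in $H_s\cup P$ and $B\lr b'$ in $H_s\cup P'$;
\item $A\nlr B$ in the layer, even if all edges inside $P$ and $P'$ are opened.
\end{itemize}
Let $\sigma^\xi(b,b')$ be its conditional expectation given the edges that are not inside a pocket. It has the following properties.
\begin{enumerate}
\item[(P1)] It is non-increasing in each edge that is not inside $H_s\cup P\cup P'$.
\item[(P2)] If it is positive, then $T^\xi_{s/2}=1$ and $A\cup P\nlr B\cup P'$.
\item[(P3)] It is at most $q_Aq_B$. Here $q_A$ is the conditional probability that $A\lr b$ in $(H_s\cup P)\setminus P'$, and $q_B$ is defined symmetrically.
\end{enumerate}

The \emph{standard boxes} $b_+,b_-$ have radius $r/(1000K)$ and are centred at depth $r/8$, on the positive and the negative first axis. Put $\sigma^\xi=\sigma^\xi(b_+,b_-)$. For a finite positive measure $m$ on boundary conditions, a superscript $m$ denotes integration in $\xi$. For example, $T^m_s=\int T_s^\xi\,m(d\xi)$, with the same configuration used for all $\xi$. We write $\|\cdot\|$ for the $L^2(\P)$ norm.

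\begin{proposition}\label{P:sep}
In both the outward and the inward case, $\|T^m_{r/64}\|\lesssim\|\sigma^m\|$, uniformly in $r\ge r_0$ and $m$.
\end{proposition}

\subsection{Proof of Proposition \ref{P:sep}}\label{S:sepproof}

We will extend the two clusters along tubes that are shielded from their surroundings. Consider two chains with $n$ boxes in total and with tubes $Z,Z'$, such that no box $2K\tilde b$ of one chain meets such a box of the other. Let $\cG$ be the $\sigma$-field of the \emph{outer} edges, meaning those inside neither $Z$ nor $Z'$.

Given a collection of pockets, call a box $\tilde b$ of either chain \emph{exposed} if $K\tilde b$ is not contained in a pocket. The \emph{wall event} $\cW$ is the event that, for every exposed $\tilde b$, no open path of outer edges in $2K\tilde b$ joins $K\tilde b$ to $\partial(2K\tilde b)$. This event is decreasing. By blocking and Harris's inequality, $\P(\cW)\ge c^n$.

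In the rest of this subsection $\eta>0$ is small, and $s_0=s_0(\eta)$ is large.

\begin{lemma}\label{L:move}
Let $s_0\le s\le r/32$. Let $b,b'$ have radius $\eta^2s/(2K)$ and centres at depth $s$, at distance at least $\eta s/2$. Then
\[
\|\sigma^m(b,b')\|\le C(\eta)(r/s)^{C_1}\|\sigma^m\|,
\]
where $C_1$ does not depend on $\eta$.
\end{lemma}

\begin{proof}
We join $b$ to $b_+$ and $b'$ to $b_-$ by two chains as above, with $P=Kb$ and $P'=Kb'$ as the only pockets. We require that
\begin{enumerate}
\item[(i)] $2K\tilde b\subset\{s<h<r/4\}$ for every exposed $\tilde b$;
\item[(ii)] $Z\subset H_{r/8}\cup Kb_+$ and $Z'\subset H_{r/8}\cup Kb_-$;
\item[(iii)] $n\le C(\eta)+C\log(r/s)$.
\end{enumerate}

To construct the chains, divide both radii by $16$ and move radially to depth $2s$. The reduction of the radii ensures (i) as the chains leave the pockets. If necessary, move one box along $\{h=2s\}$ until the two are at distance $s$. Then increase the radii to $s/(1000K)$. So far this takes $C(\eta)$ steps. From here on, doubling the depth, the radii and the lower bound on the distance takes a number of steps that does not depend on $\eta$. Once the depth lies in $[r/32,r/16]$, boundedly many steps lead the chains, around one another if necessary, to the two half-axes. They follow the axes to depth $r/8$ with radius $1/16$ of the standard one, and then grow to $b_\pm$.

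Suppose that $\cW$ occurs and $\sigma^\xi(b,b')>0$. We claim that
\begin{equation}\label{eq:disc}
A\cup Z\nlr B\cup Z'\quad\text{whatever the states of the edges inside $Z$ and $Z'$.}
\end{equation}
Indeed, a minimal open path between these sets uses only outer edges. On $\cW$, neither of its ends can lie in $Z\setminus P$ or $Z'\setminus P'$. It therefore joins $A\cup P$ to $B\cup P'$, contrary to (P2).

Now condition on $\cG$, which determines $q_A$ and $q_B$. Apply Lemma \ref{L:chain} in the networks $(H_s\cup Z)\setminus Z'$ and $(H_s\cup Z')\setminus Z$, which are conditionally independent. With probability at least $c^nq_Aq_B$, we have $A\lr b_+$ in the first and $B\lr b_-$ in the second. By (ii), \eqref{eq:disc} and (P3), we obtain the pointwise bound
\[
\E[\sigma^\xi\mid\cG]=\E[S^\xi(b_+,b_-)\mid\cG]\ge c^n\,\ind_\cW\,\sigma^\xi(b,b').
\]
Integrate in $\xi$, square, and take expectations. By (i) and (P1), $\sigma^m(b,b')$ is non-increasing in the edges on which $\cW$ depends. Harris's inequality in these edges gives
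\[
\|\sigma^m\|^2\ge c^{2n}\,\P(\cW)\,\|\sigma^m(b,b')\|^2 .
\]
The lemma follows from (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:sep}]
Let $s_0\le s\le r/64$. Write $C_A$ for the cluster of $A$ in the layer, together with its open edges. If it reaches depth $s$, consider the vertices of depth $s$ that are joined to $A$ by an open path whose other vertices have smaller depth. Let $x_A$ be the first of them in a fixed order. Thus $x_A$ is a function of $C_A$. Define $C_B$ and $x_B$ in the same way.

\emph{Step 1: the tips are isolated.} Let $I^\xi_A$ be the indicator that $T_s^\xi=1$ and that some open path off $C_A$ crosses one of the annuli around $x_A$ with radii $(\eta^2s,\eta s/3)$ and $(\eta s,s/4)$. We claim that for all $\xi,\xi'$,
\begin{equation}\label{eq:pair}
\E[I_A^\xi\,T^{\xi'}_{s/2}]\le\delta\,\E[T^\xi_{s/2}T^{\xi'}_{s/2}],\qquad\text{where }\delta=C\eta^\kappa .
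\end{equation}
Condition on $C_A$, defined using $\xi$, and on all edges inside $H_{s/2}$. This determines $x_A$ and $T^\xi_{s/2}$, and the remaining edges are independent. In these edges $T^{\xi'}_{s/2}$ is non-increasing, because its two connections to depth $s/2$ are already decided. The crossing event is increasing, and has probability at most $\delta$ by \eqref{eq:arm}. Harris's inequality gives \eqref{eq:pair}.

Since $I_A^{\xi'}\le T_{s/2}^{\xi'}$, integrating \eqref{eq:pair} against $m\otimes m$ gives $\|I^m_A\|\le\sqrt\delta\,\|T^m_{s/2}\|$. The same holds for $I^m_B$.

\emph{Step 2: isolated tips give pockets.} Put $\rho=\eta^2s/(2K)$. Cover $\{h=s\}$ by $O((r/\rho)^2)$ boxes of radius $\rho$ centred on it. Suppose that $T_s^\xi=1$ and $I_A^\xi=I_B^\xi=0$, and let $b\ni x_A$ and $b'\ni x_B$ be boxes of the cover. Then $|x_A-x_B|>\eta s$. Every cluster other than $C_A$ that meets $Kb$ stays within distance $\eta s/3$ of $x_A$, and likewise for $B$. Hence $S^\xi(b,b')=1$. Therefore
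\[
T_s^\xi\le I^\xi_A+I^\xi_B+\sum_{b,b'}S^\xi(b,b'),
\]
where the sum is over $N_s\le C(\eta)(r/s)^4$ pairs to which Lemma \ref{L:move} applies.

Fix one pair, and drop it from the notation in the next display. For $\eps>0$, conditioning on the edges outside the pockets and using (P2) gives
\[
\E\big[S^\xi\,\ind\{\sigma^\xi<\eps\}\,S^{\xi'}\big]\le\eps\,\P(\sigma^\xi>0,\ \sigma^{\xi'}>0)\le\eps\,\E[T^\xi_{s/2}T^{\xi'}_{s/2}].
\]
Splitting according to whether $\sigma^\xi(b,b')\ge\eps$, we get
\[
\|S^m(b,b')\|\le\eps^{-1}\|\sigma^m(b,b')\|+\sqrt\eps\,\|T^m_{s/2}\|.
\]
Take $\eps=\delta/N_s^2$. With Step 1 and Lemma \ref{L:move}, this yields
\begin{equation}\label{eq:rec}
\|T_s^m\|\le3\sqrt\delta\,\|T^m_{s/2}\|+C(\eta)(r/s)^{C_1+12}\|\sigma^m\|.
\end{equation}

\emph{Step 3: bounded depth.} Let $s_0\le s\le2s_0$, and suppose that $T_s^\xi=1$. There are $O(r^4)$ possible values of the pair of distinct points $(x_A,x_B)$. For each value, fix two disjoint lattice paths of length $O(s)$ in $\{s\le h\le2s\}$, leading from these points to the centres of boxes $b,b'$ as in Lemma \ref{L:move} at depth $2s$. Choose them so that each path avoids the pocket of the other.

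Open these two paths. Close all other edges touching the paths or the pockets, except for the last edges of the open paths that define $x_A$ and $x_B$. This changes edges in a fixed set of size $C(\eta)$, and it makes $S^\xi(b,b')=1$. So the conditional expectation of $S^\xi(b,b')$ given the remaining edges is at least $c(\eta)$. Also $S^\xi(b,b')\le C(\eta)\sigma^\xi(b,b')$, because the pockets have bounded size. Conditional expectation contracts the norm, so Lemma \ref{L:move} gives
\[
\|T_s^m\|\le C(\eta)\,r^{C_1+4}\|\sigma^m\|.
\]

Finally, fix $\eta$ so that $3\sqrt\delta\le2^{-C_1-13}$. Iterate \eqref{eq:rec} along $s=2^{-j}r/64$ until Step 3 applies. The resulting series converges geometrically, which proves the proposition.
\end{proof}

\subsection{Joining Two Layers}\label{S:join}

Let $|x-z|\le r$, and consider the region between $\partial\La_r(x)$ and $\partial\La_{10r}(z)$. Put a boundary condition $\zeta$ with marked classes $A,B$ on the inner sphere, and a boundary condition $\xi$ with marked classes $A',B'$ on the outer sphere. The variables $T^\zeta,\sigma^\zeta$ refer to the outward layer of the inner sphere. The variables $T^\xi,\sigma^\xi$ refer to the inward layer of the outer sphere, with $10r$ in place of $r$. Set
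\[
J^{\zeta,\xi}=\ind\{A\lr A',\ B\lr B',\ A\nlr B\}.
\]

Join the two standard boxes $b_+$ by a chain, and the two standard boxes $b_-$ by another, both of bounded length. Call the tubes $Z$ and $Z'$, and use the four standard pockets. As in Lemma \ref{L:move}, arrange that for exposed $\tilde b$ the box $2K\tilde b$ lies deeper than the standard centres in both layers. For later use, let the first chain widen so that $Z\supset\La_{r/10}(x+3ru)$.

We add one requirement to the wall event $\cW$: in each layer, no open path of outer edges crosses the shell where the depth is between $1/6$ and $1/5$ of the radius. Then $\P(\cW)\ge c$. By (P1), $\sigma^\zeta$ and $\sigma^\xi$ are non-increasing in the edges on which $\cW$ depends.

\begin{lemma}\label{L:join}
On $\cW\cap\{\sigma^\zeta\sigma^\xi>0\}$ we have $A\cup A'\cup Z\nlr B\cup B'\cup Z'$, whatever the states of the edges inside $Z$ and $Z'$. Furthermore,
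\begin{gather}
\E[J^{\zeta,\xi}\mid\cG]\gtrsim\ind_\cW\,\sigma^\zeta\sigma^\xi,\label{eq:joinpt}\\
\|J^{\zeta,m}\|^2\gtrsim\E[T^\zeta]\;\|T^m\|^2 .\label{eq:join}
\end{gather}
\end{lemma}

\begin{proof}
As for \eqref{eq:disc}, a minimal connecting path uses only outer edges and has both ends in marked classes or pockets. It cannot cross the two added shells, so it stays in one layer. This contradicts (P2).

Given $\cG$, apply the second bound of Lemma \ref{L:chain} to $A,A'$ off $Z'$, and independently to $B,B'$ off $Z$. With (P3) this gives \eqref{eq:joinpt}. Harris's inequality and the independence of the two layers then give $\|J^{\zeta,m}\|^2\gtrsim\|\sigma^\zeta\|^2\|\sigma^m\|^2$. Now \eqref{eq:join} follows from Proposition \ref{P:sep}.
\end{proof}

The following random boundary conditions will be used several times. Take $x=z=0$ and $R\ge Lr$, where the constant $L$ is so large that $\pi(10r,R)\le1/2$.

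Let $\cF_r$ be the $\sigma$-field of the edges other than $\{0,u\}$ with an endpoint in $\La_{r-1}$. Connectivity in these edges partitions $\partial\La_r$. If $0$ and $u$ are joined to two distinct classes, we mark those classes and obtain $\zeta$. Similarly, the edges of $\La_R$ that are not inside $\La_{10r}$ partition $\partial\La_{10r}$. If exactly two classes are joined to $\partial\La_R$, we mark them in a fixed order and obtain $\xi$. When $\zeta$ or $\xi$ is undefined, we set the corresponding variables to zero. Then
\begin{equation}\label{eq:bc}
T^\zeta=\ind_{\Pi(5r/4)},\qquad J^{\zeta,\xi}\le\ind_{\Pi(R)},\qquad \E[T^\xi]\ge\tfrac12\alpha(15r/2,R).
\end{equation}

Only the last bound needs proof. Suppose that the annulus with radii $(15r/2,R)$ has two crossing clusters. In each, follow an open path outwards until it first meets one of the exterior clusters that join $\partial\La_{10r}$ to $\partial\La_R$, and continue within that cluster. These two paths and the closed edges certify the event. If a third such exterior cluster exists, then $\La_{10r}\lr\partial\La_R$ occurs disjointly from it. By Reimer's inequality \cite{Rei00}, this accounts for at most half of $\alpha(15r/2,R)$.

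\begin{proposition}\label{P:qm}
For $2\le r\le R$,
\[
\alpha(2r)\asymp\alpha(r),\qquad\alpha(r)\alpha(r,R)\lesssim\alpha(R),\qquad M(r)\lesssim M(R).
\]
\end{proposition}

\begin{proof}
By monotonicity we may assume $r\ge r_0$. First take $\zeta$ as above, and let $\xi$ consist of the marked classes $\{y\in\partial\La_{10r}:\pm y_1\ge5r\}$ and singletons. By \eqref{eq:arm} and Lemma \ref{L:chain}, the outer layer is crossed within each half-space $\{\pm y_1\ge5r\}$ with probability at least $c$. Blocking between the half-spaces gives $\E[T^\xi]\ge c$. Hence \eqref{eq:join} gives $\alpha(10r)\gtrsim\alpha(5r/4)$, which proves the first claim.

The second claim follows from the first if $R<Lr$. Otherwise it follows from the first together with \eqref{eq:join} and \eqref{eq:bc}.

For the third, split the edges inside $\{3R\le|y|\le4R\}$ into $O((R/r)^3)$ groups, each inside a box of radius $r/2$. By \eqref{eq:arm} and blocking, resampling all groups changes the indicator of $\{\La_R\lr\partial\La_{6R}\}$ with probability at least $c$. Resampling one group changes it with probability at most $\alpha(r,R)$. The Efron--Stein inequality, applied conditionally on the other edges, gives $(R/r)^3\alpha(r,R)\gtrsim1$. Now use the second claim.
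\end{proof}

\section{A Lower Bound on the Number of Pivotal Edges}\label{S:piv}

This section proves the following bound, which shows that $M(R)\to\infty$ and $\beta_*<1$.

\begin{proposition}\label{P:piv}
There is $\vartheta\in(0,1)$ such that $1/\pi(R)\lesssim M(R)^{1-\vartheta}$ for all $R\ge2$.
\end{proposition}

Fix $R$. For a deterministic set $D$, let $g(D)=\P(u\lr\partial\La_R\text{ off }D)$. Let $D^*$ be the cluster of $0$ in $\La_R$ with $\{0,u\}$ deleted, and put
\[
V(R)=\E\big[\ind\{D^*\cap\partial\La_R\ne\emptyset\}\,g(D^*)^2\big]=\E\big[\ind_{\Pi(R)}\,g(D^*)\big].
\]
The second equality follows by conditioning on $D^*$. Clearly $V(R)\lesssim\pi(R)\alpha(R)$. We first improve this by a power.

\begin{lemma}\label{L:V}
There is $c_1\in(0,1)$ such that $V(R)\lesssim R^{-c_1}\pi(R)\alpha(R)$.
\end{lemma}

\begin{proof}
Let $D_r$ be the cluster of $0$ in the edges that generate $\cF_r$, and let $v_r=\E[\ind_{\Pi(R)}g(D_r)]$. Then $V(R)\le v_r\lesssim\pi(R)\alpha(R)$. So it suffices to prove that
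\begin{equation}\label{eq:contract}
v_{10r}\le(1-c)v_r\qquad\text{for }r_0\le r\le R/L.
\end{equation}

We use the boundary conditions of \eqref{eq:bc}, and include the edges that define them in $\cG$. Since $\sigma^\zeta\le T^\zeta_{r/64}$, Proposition \ref{P:sep} provides $c_0>0$ such that
\begin{equation}\label{eq:c0}
\P(\sigma^\zeta\ge c_0\mid\cF_r)\gtrsim\E[T^\zeta\mid\cF_r].
\end{equation}
Put $\Delta=g(D_r)-g(D_{10r})\ge0$. We show below that
\begin{equation}\label{eq:loss}
\E[\Delta\mid\cG]\gtrsim g(D_r)\qquad\text{on }\{\sigma^\zeta\ge c_0\}.
\end{equation}

Assume this for now. On $\cW\cap\{\sigma^\zeta\sigma^\xi>0\}$, Lemma \ref{L:join} shows that $J^{\zeta,\xi}$ is increasing in the edges inside $Z$ and $Z'$. So is $\Delta$. Harris's inequality, \eqref{eq:joinpt} and \eqref{eq:loss} give
\[
\E[J^{\zeta,\xi}\Delta\mid\cG]\gtrsim\ind_\cW\,\ind\{\sigma^\zeta\ge c_0\}\,\sigma^\xi\,g(D_r).
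\]
Take expectations and remove $\cW$ by Harris's inequality. Then use \eqref{eq:c0}, \eqref{eq:bc} and the bound $\E\sigma^\xi\gtrsim\E T^\xi$ from Proposition \ref{P:sep}. We get
\[
v_r-v_{10r}\ge\E[J^{\zeta,\xi}\Delta]\gtrsim\E[T^\zeta g(D_r)]\,\alpha(15r/2,R)\ge v_r,
\]
which is \eqref{eq:contract}.

\emph{Proof of \eqref{eq:loss}.} We work conditionally on $\cG$, and write $D=D_{10r}$. Let
\[
W=\La_{r/100}(3ru)\subset Z,\qquad U=\{y:\ ||y|-3r|\le r/200\}.
\]
The shell $U$ separates $u$ from $\partial\La_R$, and the box $\frac12W$ spans its thickness. Let $\tilde\omega$ agree with $\omega$ inside $W$ and be an independent critical percolation elsewhere. Given $D$ and its open edges, the edges of $\tilde\omega$ that do not touch $D$ are independent and critical. Hence
\begin{equation}\label{eq:cut}
\E\Delta=\P\big(\text{in }\tilde\omega,\ u\lr\partial\La_R\text{ off }D_r\text{ but not off }D\big).
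\end{equation}

Let $\mathcal A$ be the event that, in $\tilde\omega$, $u\lr\partial\La_{2r}$ off $D_r$ and $\La_{4r}\lr\partial\La_R$. It is independent of the edges inside $2W$, and $\P(\mathcal A)\ge g(D_r)$. Let $\mathcal B\subset\mathcal A$ be the event that $u\lr\partial\La_R$ in $\tilde\omega$, off $D_r\cup(U\setminus\frac12W)$. Lemma \ref{L:chain}, for a chain from $\partial\La_{2r}$ to $\partial\La_{4r}$ through $\frac12W$, gives $\P(\mathcal B)\gtrsim\P(\mathcal A)$.

Let $Q_1,\dots,Q_N$ be the clusters of the configuration $\omega_W$ inside $W$ that meet both $\frac12W$ and $\partial W$. By blocking and BK, $\P(N>n)\le(1-c)^n$. Call $Q_i$ \emph{good} if $\P(Q_i\lr\partial(2W)\mid\omega_W)\ge\eps$, and \emph{bad} otherwise. Then
\[
\P\big(\mathcal A,\text{ and }N>n\text{ or some bad }Q_i\lr\partial(2W)\text{ in }\tilde\omega\big)\le\big((1-c)^n+n\eps\big)\P(\mathcal A).
\]
Fix constants $n$ and $\eps$ that make this at most $\P(\mathcal B)/2$. Each edge inside $U$ of a path realising $\mathcal B$ belongs to some $Q_i$, and the path joins that $Q_i$ to $\partial(2W)$. So with probability at least $\P(\mathcal B)/2$, the event $\mathcal B$ occurs, $N\le n$, and all these $Q_i$ are good.

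Now condition on $\tilde\omega$ as well. By (P3), the event that $0$ is joined in $\omega$ to the inner standard box $b_+$ has probability at least $c_0$. Apply Lemma \ref{L:chain} to a chain from this box to $\partial(2W)$ whose tube lies in $Z\setminus W$. It shows that each good $Q_i$ lies in $D$ with probability at least $cc_0\eps$. If $N\le n$, then by Harris's inequality all good $Q_i$ lie in $D$ with probability at least $(cc_0\eps)^n$.

We conclude that, with probability $\gtrsim g(D_r)$, some $\tilde\omega$-open path from $u$ to $\partial\La_R$ off $D_r$ uses inside $U$ only open edges of $D$ lying in $W$. This event is determined by $D$, its open edges, and the edges of $\tilde\omega$ that are not inside $U$. Given these, blocking shows that with probability at least $c$ no $\tilde\omega$-open path off $D$ crosses $U$. The event in \eqref{eq:cut} then occurs, which proves \eqref{eq:loss}.
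\end{proof}

\begin{proof}[Proof of Proposition \ref{P:piv}]
We may assume that $R$ is large. Let $\mathcal E_\pm$ be the event that $0\lr\partial\La_R$ in $\La_{R/2}\cup\{\pm y_1>0\}$. Let $q$ be the conditional probability that $0\lr\partial\La_{R/3}$, given the edges inside $\La_{R/4}$. By \eqref{eq:arm} and Lemma \ref{L:chain}, each of $\mathcal E_\pm$ has conditional probability at least $cq$. By the Harris and Cauchy--Schwarz inequalities,
\[
\P(\mathcal E_+\cap\mathcal E_-)\gtrsim\E q^2\ge\pi(R/3)^2/\pi(R/4)\gtrsim\pi(R).
\]

On $\mathcal E_+\cap\mathcal E_-$, all pivotal edges for $\{0\lr\partial\La_R\}$ lie inside $\La_{R/2}$. If there are none, then by Menger's theorem there are two edge-disjoint connections. This has probability at most $\pi(R)^2$. Otherwise let $(x,y)$ be the last pivotal edge, oriented away from $0$. After deleting it, $x\lr0$, and $y$ has two edge-disjoint paths to $\partial\La_R$ off the cluster of $x$.

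The edges with $|x|<8$ contribute $O(\pi(R)^2)$. If $4s\le|x|<8s$ with $s\ge2$ a power of two, we look at the disjoint regions $\La_s$, $\La_s(x)$ and $\{|\cdot|\ge10s\}$. By BK, applied in the second region conditionally on the cluster of $x$, the edge contributes at most $\pi(s)V(s)\pi(10s,R)^2$. Sum over the edges and divide by $\pi(R)^2$. By \eqref{eq:arm} and Lemma \ref{L:V},
\[
\frac1{\pi(R)}\lesssim1+\sum_{s}\frac{s^3V(s)}{\pi(s)}\lesssim1+\sum_ss^{-c_1}M(s),
\]
where $s$ runs over the powers of two in $[2,R]$. By Proposition \ref{P:qm}, $M(s)\lesssim s^{3\vartheta}M(R)^{1-\vartheta}$ and $M(R)\gtrsim1$. Taking $\vartheta=c_1/6$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:pf}

Let $P_t$ be the semigroup of the dynamics. The functions
\[
\chi_S=\prod_{e\in S}\frac{\omega(e)-p_c}{\sqrt{p_c(1-p_c)}}
\]
form an orthonormal basis, and $P_t\chi_S=e^{-t|S|}\chi_S$. We write $\widehat F(S)=\langle F,\chi_S\rangle$. Let $\nabla_eF$ be the value of $F$ with $e$ open minus its value with $e$ closed.

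Fix $r\ge r_0$ and $t$ with $1/M(r)\le t\le1$. For $z\in r\Z^3$, the \emph{block} $B_z$ consists of the edges whose lower endpoint lies in $z+[0,r)^3$. Let $E_z$ be the operator that resamples $B_z$ completely, and let $P_t^z$ run the dynamics for time $t$ in $B_z$ only. Put
\[
X_z=I-E_z,\qquad Y_z=I-P^z_t .
\]
These operators act on $\chi_S$ with eigenvalues $\ind\{S\cap B_z\ne\emptyset\}$ and $1-e^{-t|S\cap B_z|}$ respectively.

\subsection{Noise in One Block}

For a boundary condition $\xi$ on $\partial\La_{10r}(z)$, let $f^\xi$ be the indicator that its marked classes are connected in $\La_{10r}(z)$.

\begin{lemma}\label{L:local}
For every finite positive measure $m$, the function $F=\int f^\xi\,m(d\xi)$ satisfies
\[
\langle F,X_zF\rangle\lesssim(\log r)\,\langle F,Y_zF\rangle .
\]
\end{lemma}

\begin{proof}
If changing $B_z$ can change $f^\xi$, then $T^\xi=1$. Hence $\langle F,X_zF\rangle\le\|T^m\|^2$. To bound the right side from below, we estimate two moments of $N=|S\cap B_z|$.

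Let $e\in B_z$ have lower endpoint $x$. Define $\zeta$ on $\partial\La_r(x)$ as in \eqref{eq:bc}, with $e$ in place of $\{0,u\}$. Then $\nabla_ef^\xi\ge J^{\zeta,\xi}$. By \eqref{eq:join} and Proposition \ref{P:qm},
\[
\sum_SN\widehat F(S)^2\asymp\sum_{e\in B_z}\|\nabla_eF\|^2\gtrsim M(r)\|T^m\|^2 .
\]

Next let $e\ne e'$ in $B_z$ have lower endpoints at distance $\ell\ge6$, and suppose that $\nabla_e\nabla_{e'}f^\xi\ne0$. Then each of the two edges is pivotal for some state of the other. So a copy of $\Pi(\ell/3)$ occurs at each edge, the annulus around $x$ with radii $(3\ell,4r)$ has two crossing clusters, and $T^\xi=1$. These four events involve disjoint sets of edges, and only the last depends on $\xi$. Since $|\nabla_e\nabla_{e'}f^\xi|\le1$, Proposition \ref{P:qm} gives
\[
\|\nabla_e\nabla_{e'}F\|^2\le\alpha(\ell/3)^2\alpha(3\ell,4r)\|T^m\|^2\lesssim\alpha(\ell)\alpha(r)\|T^m\|^2 .
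\]
For $\ell<6$, the annulus with radii $(18,4r)$ gives the bound $C\alpha(r)\|T^m\|^2$. Summing over dyadic ranges of $\ell$ and using $M(\ell)\lesssim M(r)$, we obtain
\[
\sum_SN(N-1)\widehat F(S)^2\lesssim M(r)^2(\log r)\|T^m\|^2 .
\]

Let $\tau=c/(M(r)\log r)$ with $c$ small. Then $\tau\le1-e^{-t}$, so $1-e^{-tN}\ge\tau N-\tau^2N(N-1)/2$. The two moment bounds now give $\langle F,Y_zF\rangle\gtrsim\|T^m\|^2/\log r$.
\end{proof}

\subsection{Comparison With Block Resampling}

Let $R\ge1000r$ and $f=\ind\{0\lr\partial\La_R\}$. From now on, sums over $z$ are restricted to $20r\le|z|\le R/2$. Put $X=\sum_zX_z$.

\begin{lemma}\label{L:compare}
For $\lambda=c/\log r$ with $c$ small enough, $\langle f,P_tf\rangle\le\langle f,e^{-\lambda X}f\rangle$.
\end{lemma}

\begin{proof}
For $0\le s\le1$, let
\[
\mathcal L_s=\sum_z\big((1-s)Y_z+s\lambda X_z\big),\qquad\varphi(s)=\langle f,e^{-\mathcal L_s}f\rangle .
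\]
All these operators are diagonal in the basis $(\chi_S)$. Comparing eigenvalues gives $\langle f,P_tf\rangle\le\varphi(0)$. So it suffices to show that each term of
\[
\varphi'(s)=\sum_z\langle f,(Y_z-\lambda X_z)e^{-\mathcal L_s}f\rangle
\]
is non-negative.

Fix $z$ and write $\mathcal L_s=\mathcal L'+\mathcal L''$, where $\mathcal L'$ collects the blocks that have an edge inside $\La_{10r}(z)$. There are boundedly many of them, so $0\le\mathcal L'\le C_2$. The Markov operator $e^{-\mathcal L''/2}$ acts only on edges that are not inside $\La_{10r}(z)$. When those edges are fixed, $f$ is either constant or of the form $f^\xi$. Thus, given those edges, $F=e^{-\mathcal L''/2}f$ is a constant plus a function as in Lemma \ref{L:local}. It follows that
\[
\langle f,Y_ze^{-\mathcal L_s}f\rangle\ge e^{-C_2}\langle F,Y_zF\rangle\ge\lambda\langle F,X_zF\rangle\ge\lambda\langle f,X_ze^{-\mathcal L_s}f\rangle .\qedhere
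\]
\end{proof}

\begin{lemma}\label{L:reveal}
For $0<\lambda\le1$, we have $\langle f,e^{-\lambda X}f\rangle\lesssim\lambda^{-2}\pi(R)^2/\pi(r)$.
\end{lemma}

\begin{proof}
Let $\psi$ be the indicator that $\{30r\le|y|\le R/3\}$ is crossed. Then $f\le\ind\{0\lr\partial\La_r\}\,\psi$. The Markov operator $e^{-\lambda X}$ leaves the edges inside $\La_r$ unchanged, so
\[
\langle f,e^{-\lambda X}f\rangle\le\pi(r)\langle\psi,e^{-\lambda X}\psi\rangle .
\]
Write $\psi=\sum_{\mathcal S}\psi_{\mathcal S}$, where $\psi_{\mathcal S}$ collects the Fourier terms that meet exactly the blocks in $\mathcal S$. All these blocks appear in $X$. Let $\psi_k=\sum_{|\mathcal S|=k}\psi_{\mathcal S}$.

We now repeat, for blocks, the proof of \cite[Theorem 1.8]{SS10}. Choose an integer $j\in[R/8,R/4]$ uniformly. Explore the clusters of $\partial\La_j$ in the annulus, revealing a whole block whenever one of its edges is needed. This determines $\psi$. Given $j$, the block $B_z$ is revealed with probability at most $\pi(r,||z|-j|)$. By \eqref{eq:sum}, each block is therefore revealed with probability at most $\delta=C\pi(r,R)$.

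Let $\mathcal R$ be the set of revealed blocks and $\mathcal H$ the revealed information. Let $k\ge1$. As a function of the unrevealed blocks, the part of $\psi_k$ that involves exactly $k$ blocks is the sum of the $\psi_{\mathcal S}$ with $|\mathcal S|=k$ and $\mathcal S\cap\mathcal R=\emptyset$. Hence
\[
\E[\psi_k^2\mid\mathcal H]\ge\E[\psi_k\mid\mathcal H]^2+\sum_{|\mathcal S|=k,\ \mathcal S\cap\mathcal R=\emptyset}\|\psi_{\mathcal S}\|^2 .
\]
Taking expectations gives $\|\E[\psi_k\mid\mathcal H]\|^2\le k\delta\|\psi_k\|^2$. Since $\|\psi_k\|^2=\E[\psi\,\E[\psi_k\mid\mathcal H]]$, we get $\|\psi_k\|^2\le k\delta\,\E\psi$. Finally, $\E\psi\lesssim\pi(r,R)$, and so
\[
\langle\psi,e^{-\lambda X}\psi\rangle\le(\E\psi)^2+\delta\,\E\psi\sum_{k\ge1}ke^{-\lambda k}\lesssim\lambda^{-2}\pi(r,R)^2 .
\]
The lemma follows from \eqref{eq:arm}.
\end{proof}

\subsection{Exceptional Times}

\begin{proof}[Proof of Theorem \ref{T:main}]
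By Proposition \ref{P:piv}, $\beta_*<1$. Given $0<t\le1$, let $r$ be the smallest number of the form $2^kr_0$, $k\ge0$, with $M(r)\ge1/t$. Since $M(2n)\le8M(n)$, we have $M(r)\lesssim1/t$. For $R\ge1000r$, Lemmas \ref{L:compare} and \ref{L:reveal} give
\[
\langle f,P_tf\rangle\lesssim\frac{(\log r)^2}{\pi(r)}\,\pi(R)^2 .
\]
For $R<1000r$ the same bound follows from $\langle f,P_tf\rangle\le\pi(R)$. By \eqref{eq:arm} and Proposition \ref{P:piv}, $M(r)$ grows at least like a power of $r$. Hence $(\log r)^2/\pi(r)\le C(\gamma)M(r)^\gamma$ for every $\gamma>\beta_*$. This proves \eqref{eq:main}.

The rest is the argument of \cite{SS10}. Let $\mathcal T_R$ be the set of $t\in[0,1]$ for which $0\lr\partial\La_R$ in $\omega_t$. Let $\mu_R$ be Lebesgue measure on $\mathcal T_R$ divided by $\pi(R)$, so that its expected mass is one. Fix $0<\nu<1-\beta_*$. By \eqref{eq:main},
\[
\sup_R\ \E\iint|t-t'|^{-\nu}\,\mu_R(dt)\,\mu_R(dt')<\infty .
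\]
This also bounds the second moment of the mass. By the Paley--Zygmund and Markov inequalities, with probability at least $c(\nu)$ the measure $\mu_R$ has mass at least $1/2$ and $\nu$-energy at most $C(\nu)$. With probability at least $c(\nu)$, this happens for infinitely many $R$.

On that event, a subsequential weak limit $\mu$ is non-zero, has finite $\nu$-energy, and is supported on the closure of every $\mathcal T_R$. Taking the closure adds only finitely many points to $\mathcal T_R$, and $\mu$ has no atoms. So $\mu$ is carried by $\bigcap_R\mathcal T_R$, which consists of exceptional times. By Frostman's criterion this set has dimension at least $\nu$. The process is ergodic under time shifts, so almost surely the same holds in some unit interval. Letting $\nu\uparrow1-\beta_*$ completes the proof.
\end{proof}

\section{Other Dimensions and Limitations}\label{S:lim}

We have proved only a lower bound on the dimension of the exceptional set. In view of the planar case, we expect $1-\beta_*$ to be its exact value.

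We also expect exceptional times in dimensions four and five. Our argument does not cover them, since it needs Theorem \ref{T:GLZ}. In particular, it uses the inequality $a<1$, through \eqref{eq:sum}, in Lemmas \ref{L:chain} and \ref{L:reveal}.

\end{document}
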